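\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The sharp Helson--Szeg\H{o} representation in $\R^n$]
{The sharp Helson--Szeg\H{o} representation of $\A_2$ weights in every dimension}
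\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Muckenhoupt weight $w\in\A_2(\R^n)$ satisfies $\log w=u+\sum_jR_jv_j$, where the $R_j$ are the Riesz transforms, $u$ is bounded, and the vector field $v$ has Euclidean supremum norm less than
$\beta_n=\sqrt\pi\,\Gamma(\frac n2+1)/\Gamma(\frac{n+1}2)$.
The constant is optimal for every $n$. For $n=1$ it is the number $\frac\pi2$ of Helson and Szeg\H{o}, and for $n\ge2$ this is the sharp form of a theorem of Garnett and Jones. The proof replaces complex analysis by a divergence identity for the curvatures of the level surfaces of a harmonic function. The same identity extends Pichorides' entropy inequality to the $n$-torus with the sharp constant, and gives the sharp lower bound for the tail of the Riesz transform of a positive singular measure.
\end{abstract}

\maketitle

\section{Introduction}

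The theorems of Helson and Szeg\H{o} \cite{HS} and of Hunt, Muckenhoupt, and Wheeden \cite{HMW} together show that a weight $w$ on the line satisfies the $\A_2$ condition
\[
[w]_{\A_2}=\sup_Q\,\langle w\rangle_Q\langle w^{-1}\rangle_Q<\infty
\]
exactly when
\begin{equation}\label{HS1}
\log w=u+Hv,\qquad u,v\in L^\infty,\quad \|v\|_\infty<\frac\pi2 ,
\end{equation}
where $H$ is the Hilbert transform. Grigoriadis, Paparizos, and Psaromiligkos \cite{GPP} recently derived \eqref{HS1} from the $\A_2$ condition without passing through weighted norm inequalities. Their argument, like the classical one, uses holomorphic functions.

The $\A_2$ condition makes sense on $\R^n$, with the supremum taken over cubes. There the counterpart of \eqref{HS1} is
\begin{equation}\label{HSn}
\log w=u+R\cdot v,\qquad R\cdot v=\sum_{j=1}^nR_jv_j,\qquad u\in L^\infty(\R^n),\quad v\in L^\infty(\R^n;\R^n),
\end{equation}
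where $R=(R_1,\dots,R_n)$ is the vector of Riesz transforms. Garnett and Jones \cite{GJ} proved that every $\A_2$ weight has such a representation with $v$ bounded by an unspecified constant depending only on $n$. To our knowledge, the number that takes the place of $\frac\pi2$ has not been found in any dimension $n\ge2$. We find it in all dimensions. Write $\|v\|_\infty$ for the essential supremum of the Euclidean length of $v$, and put
\[
\beta_n=\frac{\sqrt\pi\,\Gamma(\frac n2+1)}{\Gamma(\frac{n+1}2)},
\qquad\text{so that}\qquad
\beta_1=\frac\pi2,\quad\beta_2=2,\quad\beta_3=\frac{3\pi}4,\quad\beta_n\sim\sqrt{\frac{\pi n}2}.
\]

\begin{theorem}\label{main}
Let $n\ge1$. Every $w\in\A_2(\R^n)$ has a representation \eqref{HSn} with
\[
\|v\|_\infty<\beta_n .
\]
The statement is false with any smaller number in place of $\beta_n$.
\end{theorem}

One consequence is that, for $n\ge2$, no bound on $\|v\|_\infty$ characterizes $\A_2(\R^n)$. Indeed, $\beta_n>\frac\pi2$, while $v=(\frac\pi2\sgn x_1,0,\dots,0)$ represents the weight $|x_1|\notin\A_2$. A small enough bound on $v$ does imply the $\A_2$ condition; see Proposition \ref{converse}. We do not determine the best constant in that direction.

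Theorem \ref{main} comes from a sharp lower bound for the Riesz transform of a positive function. Its cleanest form is on the torus $\T^n=\R^n/\mathbb Z^n$.

\begin{theorem}\label{entropy}
Let $f\ge0$ on $\T^n$, with $\int f=1$ and $Rf\in L^1$. Then
\begin{equation}\label{ent}
\int_{\T^n}f\log f\,dx\le\beta_n\int_{\T^n}|Rf|\,dx .
\end{equation}
The coefficient $\beta_n$ cannot be lowered, even if a constant is added to the right side.
\end{theorem}

\begin{corollary}\label{boole}
Let $\mu$ be a finite positive measure on $\T^n$, with singular part $\mu_s$. Then
\[
\limsup_{\lambda\to\infty}\lambda\,\bigl|\{|R\mu|>\lambda\}\bigr|\ge\frac{\mu_s(\T^n)}{\beta_n},
\]
with equality for a point mass.
\end{corollary}

\subsection{Notation and conventions}
All functions are real valued, and $\langle g\rangle_E$ is the average of $g$ over $E$. Points of $\HH=\R^n\times(0,\infty)$ are written $X=(x,t)$, and $e=(0,\dots,0,1)$. The operators $\nabla,\dv,\Delta$ act in all $n+1$ variables, and $\nabla_x$ in the first $n$. We use the conventions $(DY)_{ij}=\partial_jY_i$ and $(a\otimes b)_{ij}=a_ib_j$. With $a_n=\Gamma(\frac{n+1}2)\pi^{-(n+1)/2}$,
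\[
Pf(X)=a_n\int_{\R^n}\frac{t\,f(y)\,dy}{|X-(y,0)|^{n+1}},
\qquad
Rf(x)=a_n\,\mathrm{p.v.}\!\int_{\R^n}\frac{x-y}{|x-y|^{n+1}}f(y)\,dy .
\]
On both $\R^n$ and $\T^n$ the multiplier of $R$ is $-i\xi/|\xi|$. We shall use
\begin{equation}\label{beta}
\beta_n=\int_0^1n(1-s^2)^{\frac n2-1}\,ds,
\qquad
a_n|S^{n-1}|=\frac n{\beta_n}.
\end{equation}

For bounded $v$, the function $R\cdot v\in\BMO$ is defined modulo constants by $\int f\,R\cdot v=-\int Rf\cdot v$ for $f$ in the Hardy space $H^1$. The class $\mathcal S_0$ of real functions with $\widehat f\in C_c^\infty(\R^n\setminus\{0\})$ is dense in $H^1$. A weight is in $\A_1$ if $\langle w\rangle_Q\le[w]_{\A_1}\operatorname{ess\,inf}_Qw$ for all cubes $Q$. The Carleson norm of a function $m\ge0$ on $\HH$ is
\[
\|m\|_{\mathcal C}=\sup_Q\frac1{|Q|}\int_Q\int_0^{\ell(Q)}m\,dt\,dx .
\]

\subsection{Historical background}
Fefferman and Stein \cite{FS} showed that every function in $\BMO(\R^n)$ has the form $u+R\cdot v$, and Uchiyama \cite{U} later constructed such a decomposition explicitly. Garnett and Jones \cite{GJ} proved that the distance from a $\BMO$ function to $L^\infty$ is comparable to the reciprocal of its exponent of exponential integrability. Their Helson--Szeg\H{o} theorem follows from this and the Fefferman--Stein decomposition. Both steps lose dimensional constants, so the choice of norm on $v$ plays no role there; we use the rotation invariant one. Varopoulos \cite{V80} gave a probabilistic proof of the distance theorem, and Nielsen and \v Siki\'c \cite{NS} have recently treated matrix weights.

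For $n=1$, Theorem \ref{entropy} is due to Pichorides \cite[Theorem 2.4]{Pi}. In higher dimensions, the fact that $f\ge0$ and $Rf\in L^1$ force $f\in L\log L$ goes back to Stein \cite{S69}. For $n=1$ the limit in Corollary \ref{boole} exists and equals $\frac2\pi\mu_s(\T)$. This is the asymptotic form of Boole's identity; see \cite{Lo,HV}.

The best known sharp inequalities for Riesz transforms are upper bounds for a single $R_j$, in which the one-dimensional constant persists. This is the case for the $L^p$ norm \cite{BW,IM} and for the weak-type constant \cite{BHV}. The full vector behaves differently: Domelevo and Petermichl \cite{DP} showed that for $n\ge2$ and $p\ne2$ its $L^p$ norm exceeds that of $H$. In our results the constant grows with the dimension, and the extremal configuration is a point mass.

\subsection{The main estimate and the structure of the proof}
We take from \cite{GPP} the plan of proving a signed estimate with an almost critical coefficient, and then applying self-improvement and the Hahn--Banach theorem. In $\R^n$ the estimate reads
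\begin{equation}\label{signed}
\bigg|\int_{\R^n}f\log w\,dx\bigg|\le M\|f\|_1+(\beta_n+\eta)\|Rf\|_1,\qquad f\in\mathcal S_0,
\end{equation}
where $\eta>0$ is arbitrary and $M$ depends only on $n$, $[w]_{\A_2}$ and $\eta$.

The one-dimensional proofs in \cite{Pi,GPP} rely on the harmonicity of $\operatorname{Re}(Z\log Z)$, where $Z$ is the holomorphic extension of $f+iHf$. This has no direct analogue. For $n\ge2$, $Z=f+i|Rf|$ and $\int f=1$, the integral of $\operatorname{Re}(Z\log Z)$ over $\T^n$ takes both signs, by the third-order computation in \cite[Section 3]{DP}. We work instead with the field $F=(PRf,Pf)$, which is the gradient of a harmonic function. For positive $f$, the entropy is controlled by the integral of $|F|$ times the mean curvature of the level surfaces of that function. Lemma \ref{calibration} writes this integrand as a divergence minus a remainder, and Harnack's inequality makes the remainder nonnegative. The formula is related in spirit to the Minkowski formulas obtained from Newton tensors \cite{Re}, and to the monotonicity formulas of \cite{CM,AM}, whose remainders also measure the failure of level sets to be umbilic.

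When $f$ changes sign, its Poisson extension is still close to a positive or a negative harmonic function at most points and scales. The rest of $\HH$ costs only a multiple of $\|f\|_1$. This takes the place of the gluing lemma of \cite{GPP}.

Section \ref{sec:prep} proves \eqref{signed}. Section \ref{sec:main} deduces Theorem \ref{main}. Section \ref{sec:torus} proves Theorem \ref{entropy} and Corollary \ref{boole}, and does not use weights.

\section{Set-up and Preparation}\label{sec:prep}

We quote three standard facts; see \cite[Chapters II--V]{S93}.
\begin{enumerate}
\item[(F1)] If $w\in\A_2$, then $\log w\in\BMO$ and $w^q\in\A_2$ for some $q>1$. Moreover, $w=w_1/w_2$ with $w_1,w_2\in\A_1$ (Jones \cite{J}). All constants depend only on $n$ and $[w]_{\A_2}$.
\item[(F2)] If $g\in\BMO$ and $b=Pg$, then $t|\nabla b|+|b(x,t)-\langle g\rangle_{B(x,t)}|\le C\|g\|_{\BMO}$, and
\[
\int_{\R^n}fg\,dx=2\int_\HH t\,\nabla Pf\cdot\nabla b\,dX,\qquad f\in\mathcal S_0 .
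\]
\item[(F3)] If $f\in\mathcal S_0$, $F=(PRf,Pf)$ and $m\ge0$, then
\[
\int_\HH|F|\,m\,dX\le C\|m\|_{\mathcal C}\bigl(\|f\|_1+\|Rf\|_1\bigr).
\]
This combines Carleson's embedding with the Stein--Weiss maximal inequality.
\end{enumerate}

For $n\ge2$ the Poisson integral of an $\A_2$ weight can diverge, so we treat the two factors in (F1) separately. Part (b) below is a variant of the Varopoulos extension \cite{V77}. It exploits the bounded lower oscillation of the logarithm of an $\A_1$ weight \cite{CR}.

\begin{lemma}\label{weights}
Let $w\in\A_1$, $b=P(\log w)$ and $W=Pw$. The following hold with $C=C(n,[w]_{\A_1})$.
\begin{enumerate}
\item[(a)] We have $|\log W-b|+t|\nabla\log W|\le C$ and $\bigl\|t|\nabla\log W|^2\bigr\|_{\mathcal C}\le C$.
\item[(b)] For each $L\ge2$ there are functions $\phi$ and $m\ge0$ on $\HH$ such that $\phi$ and $t\phi_t$ are locally Lipschitz, $\|m\|_{\mathcal C}\le C(\log L)^2/L$, and almost everywhere
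\[
|\phi-b|\le C\log L,\qquad|t\phi_t|\le C,\qquad|\nabla_x\phi|\le m,\qquad(t\phi)_{tt}\le m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\underline w(x,t)=\operatorname{ess\,inf}_{B(x,t)}w$. At every point of $B(x,t)$, the Hardy--Littlewood maximal function of $w$ is at least a constant multiple of $W(x,t)$. Hence $W\le C\underline w$, and the reverse inequality is clear. Jensen's inequality gives $\log\underline w\le\langle\log w\rangle_{B(x,t)}\le\log\underline w+C$. With (F2), we obtain
\begin{equation}\label{compare}
|\log W-\log\underline w|+|b-\log\underline w|\le C .
\end{equation}

Harnack's inequality gives $t|\nabla\log W|\le C$. Thus $\psi=b-\log W$ and $t\nabla\psi$ are bounded, and
\[
t|\nabla\log W|^2=t\Delta\psi=\dv(t\nabla\psi-\psi e).
\]
The divergence theorem on $Q\times(\tau,\ell(Q))$, with $\tau\to0$, completes the proof of (a).

For (b), define
\[
\phi^0(x,t)=\sup\{b(x+y,t+r):|y|\le r\}.
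\]
The ball $B(x+y,t+r)$ contains $B(x,t)$, so \eqref{compare} gives $b\le\phi^0\le b+C$. Each function in the supremum has gradient at most $C/t$. Therefore $\phi^0$ is locally Lipschitz, with $t|\nabla\phi^0|\le C$. Also $\phi^0(x+y,t+r)\le\phi^0(x,t)$ whenever $|y|\le r$, and so
\[
|\nabla_x\phi^0|\le m^0:=-\phi^0_t\quad\text{almost everywhere}.
\]

Let $Q$ be a cube and $\lambda\ge1$. For almost every $x\in Q$ and all $\tau>0$, \eqref{compare} gives $\phi^0(x,\tau)\le\log w(x)+C$. By (F2), $\phi^0(x,\lambda\ell(Q))\ge\langle\log w\rangle_Q-C(1+\log\lambda)$. Integrating $m^0$ in $t$ and then in $x$, we get
\[
\int_Q\int_0^{\lambda\ell(Q)}m^0\,dt\,dx\le C(1+\log\lambda)|Q| .
\]
In other words, $m^0(x,\lambda t)$ has Carleson norm at most $C(1+\log\lambda)/\lambda$. Now set
\[
\phi(x,t)=\frac1{L-1}\int_1^L\phi^0(x,\lambda t)\,d\lambda,
\qquad
m(x,t)=\frac1{L-1}\bigg(m^0(x,t)+\int_1^Lm^0(x,\lambda t)\,d\lambda\bigg).
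\]
The bounds on $\|m\|_{\mathcal C}$, $\phi-b$, $t\phi_t$ and $\nabla_x\phi$ follow from the estimates above. Finally,
\[
(t\phi)_t=\frac{L\phi^0(x,Lt)-\phi^0(x,t)}{L-1}.
\]
Hence $t\phi_t$ is locally Lipschitz and $(t\phi)_{tt}\le m^0/(L-1)\le m$.
\end{proof}

\begin{definition}\label{system}
A \emph{conjugate system} is a smooth field $F:\HH\to\R^{n+1}$ such that $DF$ is symmetric and has trace zero. We write $h=F\cdot e$ and $\Omega=\{h>0\}$. For $0\le\delta\le\frac12$, the \emph{Harnack set} of $F$ is
\[
S_\delta=\{X\in\Omega:\ t\,DF(X)\le(1+\delta)h(X)I\},
\]
where the inequality is one of quadratic forms.
\end{definition}

The components of a conjugate system are harmonic, and $F_t=\nabla h$. Since $DF$ has trace zero, its operator norm satisfies
\begin{equation}\label{DFbound}
t\|DF\|\le2nh\quad\text{on }S_\delta .
\end{equation}

If $f$ belongs to $\mathcal S_0$, or is smooth and periodic, then $F=(PRf,Pf)$ is a conjugate system with $h=Pf$. Differentiating the kernels gives
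\[
t\,DF(X)=a_n\int_{\R^n}\bigl(I-(n+1)\theta\otimes\theta\bigr)\frac{t\,f(y)\,dy}{|X-(y,0)|^{n+1}},
\qquad\theta=\frac{X-(y,0)}{|X-(y,0)|}.
\]
The matrix in the integrand has eigenvalues $1$ and $-n$. Writing $f=f_+-f_-$, we get
\begin{equation}\label{harnack}
t\,DF\le(Pf_++nPf_-)I,\qquad t\|DF\|\le nP|f| .
\end{equation}
In particular, $S_0=\HH$ when $f$ is positive.

We next fix notation for an arbitrary conjugate system. On $\Omega$ put
\[
\nu=\frac F{|F|},\qquad c=\nu\cdot e=\frac h{|F|}\in(0,1],\qquad T=D\nu=\frac{(I-\nu\otimes\nu)DF}{|F|}.
\]
At a given point, choose an orthonormal basis whose last vector is $\nu$ and in which
\begin{equation}\label{frame}
DF=|F|\begin{pmatrix}\diag(\kappa_i)&\gamma\\ \gamma^{\mathsf T}&-\sigma\end{pmatrix},
\qquad
T=\begin{pmatrix}\diag(\kappa_i)&\gamma\\0&0\end{pmatrix},
\qquad
\sigma=\sum_{i=1}^n\kappa_i .
\end{equation}
Here $\gamma\in\R^n$, and the $\kappa_i$ are the principal curvatures of the hypersurface orthogonal to $F$. The basis is used only to evaluate matrices and is never differentiated. We have $\nabla|F|=DF\,\nu$ and $|F|\Delta|F|=\tr\bigl((DF)^2\bigr)-|DF\,\nu|^2$. Therefore
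\begin{equation}\label{modulus}
F\cdot\nabla\log|F|=-|F|\sigma,\qquad
\Delta|F|=|F|\sum_i(\kappa_i^2+\gamma_i^2),\qquad
\frac{|\nabla|F||^2}{|F|}\le n\Delta|F| .
\end{equation}

For $0<s\le1$ put
\[
\rho=\frac{st}{1+sc},\qquad J=\adj(I-\rho T),
\]
where $\adj$ denotes the adjugate, and define on $\Omega$ the vector fields
\[
Y_s=\frac{J(h\nu-|F|e)}{1+sc},\qquad
Z_s=\frac1s\bigg(\frac{JF}{1+sc}-F\bigg).
\]
Since $J$ is a polynomial in $\rho T$ with constant term $I$, both fields are smooth up to $s=0$. Let $\Pi=\prod_k(1-\rho\kappa_k)$. Let $\Pi_i$ and $\Pi_{ij}$ denote this product with the factor $k=i$, respectively the factors $k=i,j$, omitted. Finally, set
\[
A=\sum_i\kappa_i\Pi_i,\qquad E=\sum_i(\kappa_i^2+\gamma_i^2)\Pi_i .
\]

\begin{lemma}\label{identities}
On $\Omega$ we have
\[
\dv Y_s=|F|\,\frac{(s+c)A}{(1+sc)^2},\qquad
\dv Z_s=|F|\,\frac{tE-cA}{(1+sc)^2}.
\]
\end{lemma}

\begin{proof}
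Consider the map $\Phi(X)=X-\rho\nu$. Its last coordinate is $t-\rho c=t/(1+sc)$, so $\rho=s\,\Phi\cdot e$. Differentiation gives $D\Phi=I-\rho T-s(\nu\otimes e)D\Phi$, that is,
\[
N\,D\Phi=I-\rho T,\qquad N=I+s\,\nu\otimes e,\qquad\det N=1+sc .
\]
Hence $\adj D\Phi=JN/(1+sc)$. Piola's identity states that
\[
\dv\bigl((\adj D\Phi)V\bigr)=\tr\bigl((\adj D\Phi)DV\bigr)
\]
for every smooth field $V$. Given a field $Y$, take $V=N^{-1}Y$. Then $Y\cdot e=(1+sc)V\cdot e$ and $DY=N\,DV+s(V\cdot e)T$. It follows that
\begin{equation}\label{piola}
\dv\frac{JY}{1+sc}=\frac{\tr(J\,DY)}{1+sc}-\frac{s\,Y\cdot e}{(1+sc)^2}\tr(JT).
\end{equation}

In the basis \eqref{frame},
\[
J=\begin{pmatrix}\diag(\Pi_i)&(\rho\gamma_i\Pi_i)_i\\0&\Pi\end{pmatrix}.
\]
Using $\Pi=(1-\rho\kappa_i)\Pi_i$, we find
\[
\tr(JT)=A,\qquad
\tr(J\,DF)=|F|\Big(A+\rho\sum_i\gamma_i^2\Pi_i-\sigma\Pi\Big)=\rho|F|E .
\]
Moreover, the matrix $(DF)J$ is symmetric: its upper left block is diagonal, and both off-diagonal blocks have entries $|F|\gamma_i\Pi_i$.

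Taking $Y=F$ in \eqref{piola} and using $\dv F=0$ gives the formula for $Z_s$. Next take $Y=h\nu-|F|e$. Then $Y\cdot e=-|F|(1-c^2)$ and
\[
DY=hT+\nu\otimes\nabla h-e\otimes\nabla|F| .
\]
Since $\nabla h=DF\,e$ and $\nabla|F|=DF\,\nu$,
\[
\tr(J\,DY)=hA+e\cdot(DF)J\nu-\nu\cdot(DF)Je=c|F|A .
\]
The formula for $Y_s$ follows from \eqref{piola}, because $c(1+sc)+s(1-c^2)=s+c$.
\end{proof}

\begin{lemma}\label{calibration}
Let $\omega(s)=(1-s^2)^{n/2}$ and $\alpha(s)=n(1-s^2)^{n/2-1}$, and define on $\Omega$
\[
G=\int_0^1\bigl(\alpha(s)Y_s+(n-1)\omega(s)Z_s\bigr)\,ds .
\]
There is $C=C(n)$ such that, for $0\le\delta\le\frac12$, the following hold on $S_\delta$:
\begin{equation}\label{calib}
\dv G\ge|F|\sigma-C\delta\,t\Delta|F|,\qquad\bigl|G+\beta_n|F|e\bigr|\le Ch .
\end{equation}
\end{lemma}

\noindent\textit{Remark.} The point $X-\rho\nu$ is the center of a ball that is tangent at $X$ to the level surface and whose radius is $s$ times the height of its center. The hemisphere centered on $\R^n$ and tangent to the level surface at $X$ has radius $t/c$. On $S_0$ we have $\kappa_i\le c/t$, so the level surface bends no more than this hemisphere. For the field of a point mass the level surfaces are exactly such hemispheres, and the first inequality in \eqref{calib} is an equality with $\delta=0$.

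\begin{proof}
By Lemma \ref{identities},
\[
\dv G=|F|\int_0^1\frac{\bigl(\alpha\,(s+c)-(n-1)c\,\omega\bigr)A+(n-1)\omega\,tE}{(1+sc)^2}\,ds .
\]
Fix a point of $\Omega$. The relations $\omega'=-s\alpha$ and $s^2\alpha=\alpha-n\omega$ give
\[
\frac{\alpha\,(s+c)-(n-1)c\,\omega}{(1+sc)^2}=-\frac{d}{ds}\,\frac{\omega}{1+sc}.
\]
Also $A=\sigma$ at $s=0$, and $d\rho/ds=t/(1+sc)^2$, so that
\[
\frac{dA}{ds}=-\frac t{(1+sc)^2}\sum_{i\ne j}\kappa_i\kappa_j\Pi_{ij},
\]
where the sum is over ordered pairs. Integrating by parts, with $\omega(0)=1$ and $\omega(1)=0$, we arrive at the identity
\begin{equation}\label{key}
\dv G=|F|\sigma+t|F|\int_0^1\frac{\omega}{(1+sc)^3}
\bigg((n-1)(1+sc)E-\sum_{i\ne j}\kappa_i\kappa_j\Pi_{ij}\bigg)ds .
\end{equation}

Suppose now that the point lies in $S_\delta$. Then $\kappa_j\le(1+\delta)c/t$, and therefore
\[
(1+sc)(1-\rho\kappa_j)\ge1-\delta sc\ge1-\delta>0 .
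\]
So all the products $\Pi_i$ and $\Pi_{ij}$ are positive, and
\[
(n-1)(1+sc)E\ge\sum_{i\ne j}\kappa_i^2\,(1+sc)(1-\rho\kappa_j)\Pi_{ij}\ge(1-\delta)\sum_{i\ne j}\kappa_i^2\Pi_{ij}.
\]
The large bracket in \eqref{key} is thus at least
\[
\sum_{i<j}(\kappa_i-\kappa_j)^2\Pi_{ij}-\delta\sum_{i\ne j}\kappa_i^2\Pi_{ij}.
\]
By \eqref{DFbound} we have $\rho\|T\|\le2nsc$, and in particular $\Pi_{ij}\le C$. The first inequality in \eqref{calib} now follows from the formula for $\Delta|F|$ in \eqref{modulus}.

The bound on $\rho\|T\|$ also gives $\|(1+sc)^{-1}J-I\|\le Csc$. Since $c|F|=h$, we get $\bigl|Y_s+|F|e\bigr|\le Ch$ and $|Z_s|\le Ch$. The second inequality in \eqref{calib} follows, because $\int_0^1\alpha\,ds=\beta_n$.
\end{proof}

We now bring in the weight. The fields whose divergences we discard must have size $O(h)$, rather than $O(|F|)$. This is what makes them harmless when $f$ changes sign.

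\begin{lemma}\label{pointwise}
Let $w\in\A_2$, $b=P(\log w)$ and $0<\delta\le\frac12$. There are constants $C=C(n,[w]_{\A_2})$ and $K=K(n,[w]_{\A_2},\delta)$, and a function $m\ge0$ with $\|m\|_{\mathcal C}\le C\delta$, with the following property. For every conjugate system $F$ there is a locally Lipschitz field $\Xi$ on $\Omega$ such that $|\Xi|\le Kh$ on $S_\delta$ and
\begin{equation}\label{pw}
2t\,\nabla h\cdot\nabla b\le\dv\Xi+(\beta_n+C\delta)\,t\Delta|F|+|F|\,m
\quad\text{almost everywhere on }S_\delta .
\end{equation}
\end{lemma}

\begin{proof}
Call a locally Lipschitz field on $\Omega$ \emph{admissible} if it is bounded by $Kh$ on $S_\delta$, for some $K$ depending only on $n$, $[w]_{\A_2}$ and $\delta$. Write $\varphi_1\preceq\varphi_2$ if $\varphi_1\le\varphi_2+\dv\Xi$ almost everywhere on $S_\delta$ for an admissible $\Xi$. Write $\varphi_1\equiv\varphi_2$ if this holds with equality. By \eqref{DFbound},
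\begin{equation}\label{grad}
t|\nabla h|\le2nh\quad\text{and}\quad t\bigl|\nabla|F|\bigr|\le2nh\quad\text{on }S_\delta .
\end{equation}

Put $\LL\psi=t\nabla h\cdot\nabla\psi-h\psi_t$. Using $\Delta h=0$, $\dv F=0$ and $F_t=\nabla h$, one checks the identities
\begin{align}
\dv\bigl(\psi(t\nabla h-he)\bigr)&=\LL\psi,\label{d1}\\
\dv(th\nabla\psi)&=2t\nabla h\cdot\nabla\psi+th\Delta\psi-\LL\psi,\label{d2}\\
\dv\bigl(t(F\cdot\nabla\psi)e-t\psi_tF\bigr)&=F\cdot\nabla\psi+\LL\psi,\label{d3}\\
\dv(th\psi_te)&=\LL\psi-t\nabla_xh\cdot\nabla_x\psi+h(t\psi)_{tt}.\label{d4}
\end{align}
They hold for smooth $\psi$. Identity \eqref{d1} holds almost everywhere if $\psi$ is locally Lipschitz, and so does \eqref{d4} if $t\psi_t$ is locally Lipschitz as well. By \eqref{d1} and \eqref{grad}, $\LL\psi\equiv0$ whenever $\psi$ is locally Lipschitz and bounded by a constant with the permitted dependence.

Write $w=w_1/w_2$ as in (F1), and let $b_i=P(\log w_i)$. By \eqref{d2} and (F2),
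\begin{equation}\label{split}
2t\nabla h\cdot\nabla b\equiv\LL b=\LL b_1-\LL b_2 .
\end{equation}

\emph{Step 1: the entropy density.} Let $p=h+\delta|F|$. We claim that
\begin{equation}\label{step1}
\frac{t|\nabla h|^2}p\preceq(\beta_n+C\delta)\,t\Delta|F| .
\end{equation}
By \eqref{calib} and \eqref{grad}, the field $G-\beta_n(t\nabla|F|-|F|e)$ is admissible. Its divergence is $\dv G-\beta_nt\Delta|F|$. Hence Lemma \ref{calibration} gives
\[
|F|\sigma\preceq(\beta_n+C\delta)\,t\Delta|F| .
\]
For $\psi=\log|F|$, the field in \eqref{d3} is admissible by \eqref{grad}. With \eqref{modulus}, this shows that $|F|\sigma\equiv\LL\log|F|$. The function $\log p-\log|F|=\log(c+\delta)$ is bounded, and $t|\nabla\log p|\le C$ on $S_\delta$. Therefore, by \eqref{d2},
\[
|F|\sigma\equiv\LL\log p\equiv2t\nabla h\cdot\nabla\log p+th\Delta\log p .
\]
Since $\Delta p\ge0$ and $h\le p$, the right side is at least
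\[
t\,\frac{2\nabla h\cdot\nabla p-|\nabla p|^2}p
=t\,\frac{|\nabla h|^2-\delta^2|\nabla|F||^2}p
\ge\frac{t|\nabla h|^2}p-n\delta\,t\Delta|F| .
\]
In the last step we used $p\ge\delta|F|$ and \eqref{modulus}. This proves \eqref{step1}.

\emph{Step 2: the numerator of $w$.} Let $W=Pw_1$, so that $\Delta\log W=-|\nabla\log W|^2$. By Lemma \ref{weights}(a) and \eqref{d2},
\[
\LL b_1\equiv\LL\log W\equiv2t\nabla h\cdot\nabla\log W-th|\nabla\log W|^2 .
\]
Since $2\nabla h\cdot\nabla\log W\le|\nabla h|^2/p+p|\nabla\log W|^2$, we obtain
\begin{equation}\label{step2}
\LL b_1\preceq\frac{t|\nabla h|^2}p+|F|\,m_1,\qquad m_1=\delta\,t|\nabla\log W|^2,\quad\|m_1\|_{\mathcal C}\le C\delta .
\end{equation}

\emph{Step 3: the denominator of $w$.} Choose $L=L(\delta)\ge2$ with $(\log L)^2/L\le\delta$. Let $\phi$ and $m_2$ be given by Lemma \ref{weights}(b) for $w_2$, so that $\|m_2\|_{\mathcal C}\le C\delta$. By \eqref{d4},
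\[
-\LL b_2\equiv-\LL\phi\equiv-t\nabla_xh\cdot\nabla_x\phi+h(t\phi)_{tt}.
\]
On $S_\delta$ the right side is at most $(2n+1)h\,m_2\le(2n+1)|F|\,m_2$. Combining this with \eqref{split}, \eqref{step1} and \eqref{step2} proves \eqref{pw} with $m=m_1+(2n+1)m_2$.
\end{proof}

The next lemma joins the region where $h$ behaves like a positive harmonic function to the region where $-h$ does.

\begin{lemma}\label{gluing}
Let $0\ne f\in\mathcal S_0$, $F=(PRf,Pf)$ and $0<\delta\le\frac12$. There are smooth functions $\zeta^\pm:\HH\to[0,1]$ with disjoint supports, such that $\zeta^\pm$ is supported in the Harnack set $S_\delta$ of $\pm F$ and
\begin{equation}\label{cut}
\int_\HH\Bigl(|h|\,|\nabla\zeta^+|+|h|\,|\nabla\zeta^-|+(1-\zeta^+-\zeta^-)|\nabla h|\Bigr)dX\le C(n,\delta)\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof depend on $n$ and $\delta$. Choose $0<\varepsilon<\frac14$ such that
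\[
\frac{1+n\varepsilon}{(1-\varepsilon)(1-2\varepsilon)}\le1+\delta .
\]
For $k\in\mathbb Z$ let $I_k=[2^k,2^{k+2}]$ and $f_k=h(\cdot,\varepsilon2^k)$, a nonzero element of $\mathcal S_0$. For $t>\varepsilon2^k$ put
\[
h_k^\pm(x,t)=P\bigl((f_k)_\pm\bigr)(x,t-\varepsilon2^k),\qquad U_k=h_k^++h_k^- .
\]
The functions $h_k^\pm$ are positive and harmonic, and $h=h_k^+-h_k^-$. If $t\in I_k$, then $t-\varepsilon2^k\ge(1-\varepsilon)t$. So \eqref{harnack}, applied to $f_k$, and Harnack's inequality give
\begin{equation}\label{local}
t\,DF\le\frac{h_k^++nh_k^-}{1-\varepsilon}\,I,\qquad t|\nabla h_k^\pm|\le Ch_k^\pm,\qquad t\in I_k .
\end{equation}

Take a smooth partition of unity $(\varphi_k)$ on $(0,\infty)$, with $\varphi_k\ge0$ supported in $I_k$ and $|\varphi_k'|\le C2^{-k}$. Take a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\varepsilon/2]$ and to $0$ on $[\varepsilon,\infty)$. Define
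\[
\zeta^\pm=\sum_k\varphi_k(t)\,\chi\bigl(h_k^\mp/U_k\bigr).
\]
By \eqref{local}, $|\nabla\zeta^\pm|\le C/t$. At a point of the support of $\zeta^+$ there is $k$ with $t\in I_k$ and $h_k^-\le\varepsilon U_k$. Then $h\ge(1-2\varepsilon)U_k>0$, and \eqref{local} shows that the point lies in $S_\delta$. The same argument applies to $\zeta^-$ and $-F$. In particular, the supports are disjoint.

Let $\mathcal B_k$ be the set where $t\in I_k$ and $\min(h_k^+,h_k^-)\ge\varepsilon U_k/2$. The union of these sets is closed in $\HH$. Outside it, $h\ne0$ and $\zeta^\pm$ equals the indicator of $\{\pm h>0\}$, so the integrand in \eqref{cut} vanishes. On $\mathcal B_k$ the integrand is at most
\[
\frac{CU_k}t\le C2^{-k}\min(h_k^+,h_k^-)=C2^{-k-1}(U_k-|h|).
\]
The function $\mathcal N(t)=\|h(\cdot,t)\|_1$ is nonincreasing and at most $\|f\|_1$, and $\int U_k(x,t)\,dx=\mathcal N(\varepsilon2^k)$. Therefore the left side of \eqref{cut} is at most
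\[
C\sum_k\bigl(\mathcal N(\varepsilon2^k)-\mathcal N(2^{k+2})\bigr)\le C\|f\|_1 .
\]
The last inequality holds because the intervals $[\varepsilon2^k,2^{k+2}]$ have bounded overlap.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{estimate}
Let $w\in\A_2(\R^n)$ and $\eta>0$. Then \eqref{signed} holds for all $f\in\mathcal S_0$, with $M$ depending only on $n$, $[w]_{\A_2}$ and $\eta$.
\end{proposition}

\begin{proof}
Let $0\ne f\in\mathcal S_0$, $F=(PRf,Pf)$ and $b=P(\log w)$. The field $F$ is smooth up to $t=0$, and $F$ and its derivatives decay faster than any power of $|X|$. For $a>0$ the function $(|F|^2+a^2)^{1/2}-a$ is smooth and subharmonic. Green's formula for this function, followed by Fatou's lemma as $a\to0$, gives
\begin{equation}\label{green}
\int_{\{F\ne0\}}t\Delta|F|\,dX\le\int_{\R^n}|F(x,0)|\,dx\le\|f\|_1+\|Rf\|_1 .
\end{equation}

Fix $0<\delta\le\frac12$ and take $\zeta^\pm$ from Lemma \ref{gluing}. Below, $C$ depends only on $n$ and $[w]_{\A_2}$, while $M$ may also depend on $\delta$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put
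\[
\xi_j(X)=\bigl(1-\chi(jt)\bigr)\chi(|X|/j).
\]
These functions have compact support in $\HH$ and tend to $1$ pointwise. Since $\|h(\cdot,t)\|_1\le\|f\|_1$, we have $\int|h||\nabla\xi_j|\,dX\le C\|f\|_1$.

Multiply \eqref{pw} by $\zeta^+\xi_j$, which is supported in a compact subset of $S_\delta$, and integrate. By \eqref{cut}, the divergence term contributes at most
\[
K\int_\HH|h|\bigl(|\nabla\zeta^+|+|\nabla\xi_j|\bigr)dX\le M\|f\|_1 .
\]
The function $t\nabla h\cdot\nabla b$ is integrable, because $t|\nabla b|\le C$. Letting $j\to\infty$ and using (F3), we obtain
\[
2\int_\HH\zeta^+t\nabla h\cdot\nabla b\,dX
\le M\|f\|_1+(\beta_n+C\delta)\int_\HH\zeta^+t\Delta|F|\,dX+C\delta\|Rf\|_1 .
\]
Lemma \ref{pointwise}, applied to $w^{-1}$ and $-F$, gives the same inequality with $\zeta^-$ in place of $\zeta^+$. Finally, by \eqref{cut},
\[
2\int_\HH(1-\zeta^+-\zeta^-)\,t|\nabla h||\nabla b|\,dX\le M\|f\|_1 .
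\]
Add these three inequalities. Since $\zeta^++\zeta^-\le1$, (F2) and \eqref{green} give
\[
\int_{\R^n}f\log w\,dx\le M\|f\|_1+(\beta_n+C\delta)\|Rf\|_1 .
\]
It remains to choose $\delta$ with $C\delta\le\eta$ and to apply the result to both $f$ and $-f$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

The passage from the signed estimate to the representation follows \cite[Section 3]{GPP}.

\begin{proposition}\label{forward}
Every $w\in\A_2(\R^n)$ has a representation \eqref{HSn} with $\|v\|_\infty<\beta_n$.
\end{proposition}

\begin{proof}
By (F1), $w^q\in\A_2$ for some $q>1$. Apply Proposition \ref{estimate} to $w^q$ with $\eta=(q-1)\beta_n/2$, and divide by $q$. We get a constant $M$ such that
\[
\bigg|\int f\log w\,dx\bigg|\le M\|f\|_1+\beta\|Rf\|_1,\qquad f\in\mathcal S_0,
\qquad\text{where }\ \beta=\frac{q+1}{2q}\,\beta_n<\beta_n .
\]
Give $L^1(\R^n)\oplus L^1(\R^n;\R^n)$ the norm $M\|g\|_1+\beta\|k\|_1$. On the subspace of pairs $(f,Rf)$ with $f\in\mathcal S_0$, the functional $(f,Rf)\mapsto\int f\log w$ has norm at most one. By the Hahn--Banach theorem there are $u_0$ and $v$, with $\|u_0\|_\infty\le M$ and $\|v\|_\infty\le\beta$, such that
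\[
\int f\log w\,dx=\int fu_0\,dx-\int Rf\cdot v\,dx=\int f\,(u_0+R\cdot v)\,dx,\qquad f\in\mathcal S_0 .
\]
The $\BMO$ function $\log w-u_0-R\cdot v$ annihilates a dense subspace of $H^1$, so it is constant. Adding this constant to $u_0$ gives $u$.
\end{proof}

\begin{proposition}\label{sharp}
If $w(x)=|x|^a$ satisfies \eqref{HSn}, then $\|v\|_\infty\ge|a|\beta_n/n$.
\end{proposition}

\begin{proof}
Let $P_t(x)=a_nt(|x|^2+t^2)^{-(n+1)/2}$, and put $f=P_\varepsilon-P_1\in H^1$ for $0<\varepsilon<1$. Then $\|f\|_1\le2$, and scaling gives $\int f\log|x|\,dx=\log\varepsilon$. Moreover,
\[
Rf(x)=a_n\frac x{|x|^{n+1}}\bigl(k(|x|/\varepsilon)-k(|x|)\bigr),
\qquad k(r)=\bigg(\frac{r^2}{1+r^2}\bigg)^{\frac{n+1}2}.
\]
The function $k$ increases from $0$ to $1$. By Frullani's integral and \eqref{beta}, $\|Rf\|_1=\frac n{\beta_n}\log\frac1\varepsilon$. Pairing \eqref{HSn} with $f$ gives
\[
|a|\log\frac1\varepsilon\le2\|u\|_\infty+\frac n{\beta_n}\|v\|_\infty\log\frac1\varepsilon .
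\]
Divide by $\log\frac1\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

Since $|x|^a\in\A_2(\R^n)$ for $|a|<n$, Propositions \ref{forward} and \ref{sharp} prove Theorem \ref{main}.

\smallskip
\noindent\textit{Remark.} If $w\in\A_p$ and $r=\max(1,p-1)$, then $w^{1/r}\in\A_2$. Thus $w$ has a representation \eqref{HSn} with $\|v\|_\infty<r\beta_n$. This bound is also optimal for every $1<p<\infty$, because $|x|^a\in\A_p$ for $-n<a<n(p-1)$.

\smallskip
The converse with a small constant is known \cite{GJ}. We record an explicit version, obtained by the method of rotations. We make no claim that it is optimal for $n\ge2$. For $n=1$, it combines with Theorem \ref{main} to give the equivalence \eqref{HS1}.

\begin{proposition}\label{converse}
If \eqref{HSn} holds with $\|v\|_\infty<\beta_n/n$, then $w\in\A_2(\R^n)$.
\end{proposition}

\begin{proof}
Fix a ball $B$, and let $v_0=v\mathbf 1_{2B}$. The oscillation of $u+R\cdot(v-v_0)$ on $B$ is bounded independently of $B$. So it suffices to bound $\langle\exp|R\cdot v_0|\rangle_B$ uniformly. Let $H_\theta$ be the Hilbert transform in the direction $\theta$, and let $d\theta$ be normalized measure on $S^{n-1}$. By \eqref{beta},
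\[
R\cdot v_0=\int_{S^{n-1}}H_\theta g_\theta\,d\theta,\qquad g_\theta=\frac{\pi n}{2\beta_n}\,\theta\cdot v_0 ,
\]
and $\sup_\theta\|g_\theta\|_\infty<\frac\pi2$. Zygmund's theorem \cite[Chapter III]{G} gives $\int_I\exp|Hg|\le C_a|I|$ whenever $g$ is supported in an interval $I$ and $\|g\|_\infty\le a<\frac\pi2$. Applying it on each line parallel to $\theta$, we get $\langle\exp|H_\theta g_\theta|\rangle_B\le C$. Jensen's inequality in $\theta$ finishes the proof.
\end{proof}

\section{Proofs of Theorem \ref{entropy} and Corollary \ref{boole}}\label{sec:torus}

\begin{proof}[Proof of inequality \eqref{ent}]
Suppose first that $f$ is smooth and positive, and let $F=(PRf,Pf)$. This field is periodic in $x$ and smooth up to $t=0$. As $t\to\infty$, $F\to e$ and $DF\to0$ exponentially. By \eqref{harnack}, $S_0=\HH$. Lemma \ref{calibration} with $\delta=0$ and \eqref{modulus} give
\[
\dv\bigl(G+F\log|F|\bigr)=\dv G-|F|\sigma\ge0 .
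\]
Hence $\int_{\T^n}(G\cdot e+h\log|F|)\,dx$ is a nondecreasing function of $t$. At $t=0$ we have $J=I$, and therefore
\[
-G\cdot e=|F|(1-c^2)\int_0^1\frac{\alpha\,ds}{1+sc}+(n-1)f\int_0^1\frac{c\,\omega\,ds}{1+sc}
\le\beta_n\frac{|Rf|^2}{|F|}+\Lambda f,
\]
where $\Lambda=(n-1)\int_0^1\omega(1+s)^{-1}ds$. As $t\to\infty$, we have $c\to1$ and $tT\to0$, so $G\cdot e+h\log|F|\to-\Lambda$ uniformly. Since $\int f=1$, comparing $t=0$ with $t=\infty$ gives
\[
\int_{\T^n}f\log\sqrt{f^2+|Rf|^2}\,dx\le\beta_n\int_{\T^n}\frac{|Rf|^2}{\sqrt{f^2+|Rf|^2}}\,dx .
\]
This is stronger than \eqref{ent}. For general $f$, apply \eqref{ent} to $Pf(\cdot,\varepsilon)$, whose Riesz transform has $L^1$ norm at most $\|Rf\|_1$. Then let $\varepsilon\to0$ and use Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{boole} and of the sharpness in Theorem \ref{entropy}]
We may assume that $\mu(\T^n)=1$. For $\lambda>1$, let $Q_j$ be the maximal half-open dyadic cubes with $\mu(Q_j)>\lambda|Q_j|$. Their union $O$ carries $\mu_s$, and outside $O$ the measure $\mu$ has a density at most $\lambda$. Let $g$ equal this density outside $O$, and $\mu(Q_j)/|Q_j|$ on $Q_j$. Then $\int g=1$ and $0\le g\le2^n\lambda$, so $\|Rg\|_2^2\le2^n\lambda$. Since $g>\lambda$ on $O$,
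\[
\int g\log g\,dx\ge\mu_s(\T^n)\log\lambda-1 .
\]

The set $O^*=\bigcup_j3Q_j$ has measure at most $3^n/\lambda$. The usual Calder\'on--Zygmund estimate gives $\int_{\T^n\setminus O^*}|R\mu-Rg|\,dx\le C(n)$. Since $|Rg|\le\min(|Rg|,\lambda)+|Rg|^2/\lambda$, it follows that
\[
\|Rg\|_1\le\int_{\T^n}\min(|R\mu|,\lambda)\,dx+C(n).
\]
Applying \eqref{ent} to $g$, we conclude that
\[
\mu_s(\T^n)\log\lambda\le\beta_n\int_0^\lambda\bigl|\{|R\mu|>r\}\bigr|\,dr+C(n),\qquad\lambda>1 .
\]
Dividing by $\log\lambda$ and letting $\lambda\to\infty$ proves the inequality in the corollary.

If $\mu$ is the unit mass at the origin, then $|R\mu(x)|=a_n|x|^{-n}+O(1)$ on $[-\frac12,\frac12]^n$. By \eqref{beta},
\[
\lim_{\lambda\to\infty}\lambda\,\bigl|\{|R\mu|>\lambda\}\bigr|=\frac{a_n|S^{n-1}|}n=\frac1{\beta_n},
\]
which is the stated equality. Finally, suppose that \eqref{ent} holds with a coefficient $\beta>0$ and an additive constant. The argument above then shows that this limit is at least $1/\beta$. Hence $\beta\ge\beta_n$.
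\end{proof}

\end{document}
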